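\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\eps}{\varepsilon}
\newcommand{\pick}{\operatorname{pick}}
\newcommand{\find}{\operatorname{find}}

\begin{document}

\title{Constant-Depth Sampling of Markov Chains\\ with Application to Small-Space Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the full trajectory of any Markov chain with $S$ states and $n$ steps can be sampled, to total variation error $\eps$, by a Boolean circuit of absolute constant depth and size polynomial in $n$, $S$ and $1/\eps$. Earlier samplers need unbounded depth, superpolynomial size, a bounded state space or special structure. It follows that every small-space source of polynomial width can be sampled in $\AC$ to any inverse-polynomial error. So can prefix sums of random bits, input--output pairs of arbitrary linear threshold functions, and measurement outcomes of matrix product states of bounded bond dimension.
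\end{abstract}

\section{Introduction}

A finite Markov chain is specified by a starting state $x_0\in[S]=\{1,\dots,S\}$ and kernels $p_1,\dots,p_n$ on $[S]$. Its trajectory $X_{1:n}$ has law
\begin{equation}\label{eq:chain}
p(x_{1:n})=\prod_{t=1}^n p_t(x_t\,|\,x_{t-1}).
\end{equation}
Random walks on graphs, posteriors of hidden Markov models and runs of small-memory randomised algorithms all take this form.

A circuit \emph{samples} a distribution within $\eps$ if its output on uniformly random bits is within total variation distance $\eps$ of that distribution. Our circuits have NOT gates and unbounded fan-in AND and OR gates, and $\AC$ means constant depth and polynomial size. Such circuits cannot run even a two-state chain from its increments, since they cannot compute parity \cite{Hastad}. A sampler may use its random bits in a different way, however, and sampling can be much easier than computing \cite{Viola12}.

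We look for a sampler of \eqref{eq:chain} with three properties.
\begin{enumerate}[label={(R\arabic*)}]
\item \textbf{Constant depth}: the depth does not depend on the chain or the error.\label{r1}
\item \textbf{Polynomial size}: the size is polynomial in $S$ as well as in $n$ and $1/\eps$.\label{r2}
\item \textbf{Arbitrary kernels}: no mixing, homogeneity or algebraic structure is assumed.\label{r3}
\end{enumerate}
Any two of these can be met by known methods. The problem of sampling random walks on graphs is recorded in \cite[Appendix E]{Zhang}, which solves it for a chain that stays fixed as $n$ grows. When $S$ grows polynomially, it becomes the question of whether small-space sources \cite{KRVZ,CGZ} can be sampled in $\AC$. To our knowledge this was open even for the simple random walk on the integers, whose trajectory is the prefix-sum distribution studied in \cite{Viola23}. We show that all three properties can be met.

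\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For all $n,S\ge2$, every chain \eqref{eq:chain} and every $\eps\in(0,1/2]$, some circuit of depth at most $C$ and size at most $(nS/\eps)^C$ samples $X_{1:n}$ within $\eps$.
\end{theorem}

Throughout, $M=nS/\eps$ and all constants hidden by $O(\cdot)$ are absolute. Our contributions are as follows.
\begin{itemize}
\item We construct a hierarchy of $O(\log M)$ coarser chains, adapted to the dependence in \eqref{eq:chain}. When the hierarchy is sampled from the top down, all the choices that lead to a given $X_t$ can be named with $O(\log M)$ bits, and the name can be decoded and checked in constant depth.
\item We deduce that no polynomial-width source is at inverse-polynomial distance from all of $\AC$, and obtain constant-depth samplers for several concrete distributions.
\end{itemize}

Section~\ref{sec:related} reviews existing samplers, which are compared in Table~\ref{tab}. Section~\ref{sec:coarse} builds the hierarchy and Section~\ref{sec:sampler} samples from it. Section~\ref{sec:stitch} shows that the choices leading to $X_t$ are nearly independent given a short hint, and Section~\ref{sec:circuit} turns this into a circuit. Applications are in Section~\ref{sec:apps} and remaining questions in Section~\ref{sec:disc}.

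\section{Background and Related Work}\label{sec:related}

\subsection{Midpoint Sampling and Pointer Chasing}

The standard parallel sampler draws $X_n$, then $X_{n/2}$ given both endpoints, and recurses on the two halves \cite{Teng,AHSS,DangErmon}. Each $X_t$ is then the result of composing $O(\log n)$ random maps on a set of size $M^{O(1)}$. A constant-depth circuit of size $M^{O(m)}$ composes $m$ such maps by guessing the intermediate values and checking them in parallel \cite{Nep}. Taking $m=2$ repeatedly gives depth $O(\log\log n)$. Taking $m=(\log n)^\gamma$ for a fixed $\gamma>0$ gives constant depth and quasi-polynomial size. Guessing only the states, all at once, costs $n^{O(\log S)}$.

The obstacle in each case is that $\Theta(\log n)$ successive lookups are made, each at an address of $\Theta(\log S)$ bits returned by the previous one.

\begin{table}[t]
\centering\small
\begin{tabular}{l|c|c|c}
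Sampler & Chains & Depth & Size\\ \hline
Midpoint sampling & all & $O(\log n)$ & $M^{O(1)}$\\
\quad composing maps in pairs & all & $O(\log\log n)$ & $M^{O(1)}$\\
\quad composing $(\log n)^\gamma$ maps & all & $O(1/\gamma)$ & $M^{O((\log n)^\gamma)}$\\
\quad guessing all states & all & $O(1)$ & $M^{O(1)}n^{O(\log S)}$\\
Randomised products \cite{Kilian} & uniform steps in a group & $O(1)$ & $M^{O(1)}$\\
Finite-state samplers \cite{Zhang} & one fixed chain & constant$^\dagger$ & polynomial$^\dagger$\\ \hline
Theorem~\ref{thm:main} & all & $O(1)$ & $M^{O(1)}$
\end{tabular}
\caption{Trajectory samplers, with $M=nS/\eps$. $^\dagger$The constants may depend on the chain.}\label{tab}
\end{table}

\subsection{Constant-Depth Samplers}

Parity and group products can be sampled together with their inputs by drawing the partial products first \cite{BL,Kilian}. Viola \cite{Viola12} sampled the input--output pairs of every symmetric function in $\AC$. The closest result to ours is that of Zhang et al.\ \cite{Zhang}, who treat runs of a fixed finite automaton and trajectories of a fixed finite chain. Their samplers use few random bits and are exact in the dyadic case. We claim neither property, but we allow polynomially many states and arbitrary time dependence.

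\subsection{Lower Bounds and Small-Space Sources}

A \emph{source of width $w$} is a random walk through a layered graph with $w$ vertices per layer and arbitrary transition probabilities, in which each edge prints one bit \cite{KRVZ}. Chattopadhyay, Goodman and Zuckerman \cite{CGZ} proved sampling lower bounds for this model that parallel those for $\AC$ \cite{LV}. The two classes have continued to be handled by separate arguments \cite{BKMO}. For the weaker model of shallow decision forests, prefix sums are known to be hard \cite{Viola23}.

\subsection{Tools}

Our proof is self-contained but adapts several known ideas. Merging neighbouring blocks in rounds, while blocks above a growing threshold wait, comes from recompression of strings \cite{Jez,KRRW}. Attaching part of a trajectory to a compatible part from a pool of other samples is the operation behind backward simulation \cite{GDW} and particle stitching \cite{DS}. We use it to approximate a law by a mixture of product measures, a goal also pursued in \cite{Austin}. Rejection sampling from a shared stream is the correlated sampling of \cite{Holenstein}, and naming the accepted point relative to a second distribution follows \cite{BR}.

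\section{Adaptive Coarse-Graining}\label{sec:coarse}

\subsection{Balancing with Marginals}

This subsection is motivation only. A natural measure of dependence between two points $u,v$ of a trajectory is $p(u,v)/(p(u)p(v))$. We would like to merge the most strongly dependent steps first, so that every later split has comparable dependence on its two sides. Which steps are merged then depends on the trajectory, and to keep the Markov property we must record some of these decisions in the state. A rare record can change the marginals greatly, and with them the measure of dependence. We therefore replace the marginals by reference weights that never decrease from one level to the next.

\subsection{Balancing with Reference Weights}

Let $V_0=\{0,\dots,n\}\times[S]$ and $V_j=V_0\times\{0,1\}^j$. A \emph{node} $v\in V_j$ consists of a time $\tau(v)$, a state and $j$ \emph{labels}. By convention every node also has a $0$th label, equal to $0$. Deleting the last labels projects $V_j$ onto $V_i$ for $i<j$. We apply this projection silently whenever a node is passed to a function or matrix of a lower level. The \emph{source} is $o=(0,x_0,0,\dots,0)$, and the \emph{sinks} are the nodes of time $n$. Write $\ell(u,v)=\max\{\tau(v)-\tau(u),0\}$.

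Level $j$ has a nonnegative matrix $A_j$ on $V_j$. An \emph{edge} is a pair with $A_j(u,v)>0$, and its \emph{length} $\ell(u,v)$ will always be positive. The weight of a walk is the product of the entries along it. A \emph{path} is a walk from the source to a sink. We start with
\[
A_0\big((t-1,x),(t,x')\big)=p_t(x'\,|\,x)
\]
and all other entries zero, so that the weights of level-$0$ paths are given by \eqref{eq:chain}.

Given $A_j$, define a row vector $f_j$ and a column vector $g_j$ on $V_j$ by
\[
f_j=f_{j-1}\sum_{r\ge0}(A_j/2)^r,\qquad g_j=\sum_{r\ge0}(A_j/2)^r\,g_{j-1},\qquad f_{-1}=g_{-1}\equiv1 .
\]
The sums are finite because edges move forward in time. Since $f_j=f_{j-1}+f_jA_j/2$, and likewise for $g_j$, we have entrywise
\begin{equation}\label{eq:ref}
f_j\ge f_{j-1}\ge1,\qquad g_j\ge g_{j-1}\ge1,\qquad f_jA_j\le2f_j,\qquad A_jg_j\le2g_j .
\end{equation}
Set
\[
H_j(u,v)=16^{-j}\,\ell(u,v)^{10}\,g_j(u)f_j(v),
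\]
and note that $H_{j+1}\ge H_j/16$. An edge is \emph{strong} if $A_j(u,v)>H_j(u,v)/32$, and \emph{weak} otherwise. Split $A_j=B_j+D_j$ into its strong and weak entries. The next level is
\begin{equation}\label{eq:next}
A_{j+1}=\begin{pmatrix}D_j+B_j^4& B_j+B_j^2+B_j^3\\ D_j&0\end{pmatrix},
\end{equation}
where the block rows and columns correspond to the values $0$ and $1$ of the new label. Each entry of $A_{j+1}$ is the total weight of certain level-$j$ walks, which we call the \emph{groups} of that edge. A group has between one and four edges. If it has more than one, all of them are strong.

Finally, put
\[
J_0=\big\lceil\log_2(n^{10}|V_0|^2/\eps)\big\rceil,\qquad J=J_0+\lceil\log_2n\rceil .
\]
Thus $J=O(\log M)$ and $|V_J|=M^{O(1)}$.

\begin{proposition}\label{prop:levels}
\begin{enumerate}[(a)]
\item At each level the path weights sum to one. Drawing a level-$(j+1)$ path by weight, and independently replacing each edge by one of its groups with probability proportional to weight, gives a level-$j$ path drawn by weight.
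\item Both $g_J(o)$ and the sum of $f_J$ over the sinks are at most $M^{O(1)}$.
\item The probability $\kappa$ that the level-$J$ path is a single edge is at least $1-\eps/4$.
\end{enumerate}
\end{proposition}

The hierarchy therefore represents the chain exactly, and it usually closes after logarithmically many levels.

\begin{proof}
Take a level-$j$ walk. Make each weak edge a group. Cut each maximal run of strong edges into groups of four from the left, followed by a remainder of at most three edges. Give label $1$ to the end of each nonempty remainder and label $0$ to all other group boundaries. This is the only grouping allowed by \eqref{eq:next} that starts with label $0$, because a group of one to three strong edges must be followed by a weak edge or by the end of the walk. Starting with label $1$, the grouping is again unique, and it exists only if the walk is empty or begins with a weak edge. This proves (a). It also couples all levels, with each path a function of the one below.

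Let $\alpha_j(v)$ be the total weight of walks from the source to $v$, and $\beta_j(v)$ the total weight of walks from $v$ to a sink. The empty walk has weight one. Then $\alpha_jA_j\le\alpha_j$ and $A_j\beta_j\le\beta_j$. Uniqueness of the grouping gives
\[
\alpha_{j+1}(v,0)+\alpha_{j+1}(v,1)=\alpha_j(v),\qquad \beta_{j+1}(v,\sigma)\le\beta_j(v)\quad(\sigma=0,1).
\]
Summing the series that define $f_{j+1}$ and $g_{j+1}$,
\[
f_{j+1}\beta_{j+1}\le2\sum_{v\in V_{j+1}}f_j(v)\beta_{j+1}(v)\le4f_j\beta_j,\qquad
\alpha_{j+1}g_{j+1}\le2\sum_{v\in V_{j+1}}\alpha_{j+1}(v)g_j(v)=2\alpha_jg_j .
\]
In the same way $f_0\beta_0\le2|V_0|$ and $\alpha_0g_0\le2(n+1)$. Hence
\[
f_j\beta_j\le2|V_0|4^j,\qquad \alpha_jg_j\le2|V_0|2^j .
\]
Since $\beta_J=1$ at sinks and $\alpha_J(o)=1$, this proves (b).

The expected number of weak edges on the level-$j$ path is
\[
\alpha_jD_j\beta_j\le\frac{n^{10}}{32\cdot16^j}(\alpha_jg_j)(f_j\beta_j)\le\frac{n^{10}|V_0|^2}{8\cdot2^j}.
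\]
The sum over $j\ge J_0$ is at most $\eps/4$. If there are no weak edges from level $J_0$ onwards, each level turns $k$ edges into $\lceil k/4\rceil$. A single edge then remains at level $J$, proving (c).
\end{proof}

\begin{proposition}\label{prop:side}
Let $0\le i\le j$ and $v\in V_j$.
\begin{enumerate}[(a)]
\item If the $i$th label of $v$ is $0$, then $A_j(u,v)\le256^{j-i}H_j(u,v)$ for all $u$.
\item If the $i$th label of $v$ is $1$, then $A_j(v,u)\le256^{j-i}H_j(v,u)$ for all $u$.
\end{enumerate}
\end{proposition}

In words, every node has a side on which its edges are not much above the threshold for being strong. The bound holds for every edge on that side, with no exceptional event.

\begin{proof}
We first take $i=j$. An edge leaving a node whose last label is $1$ has weight at most $H_{j-1}/32\le H_j$, which gives (b). We prove (a) by induction. At level $0$, every edge satisfies $A_0\le1\le H_0$.

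Assume (a) with $i=j$, and consider a level-$j$ walk $u=v_0,v_1,\dots,v_4=v$. By \eqref{eq:next}, two consecutive nodes cannot both have $j$th label $1$. So at least two of the four edges end in a node with label $0$, and one of these two has length at most $\ell(u,v)/2$. If it is the $m$th edge, its weight is at most $16^{-j}(\ell(u,v)/2)^{10}g_j(v_{m-1})f_j(v_m)$. Summing over $m$ and over the interior nodes, and using \eqref{eq:ref},
\[
B_j^4(u,v)\le16^{-j}\Big(\frac{\ell(u,v)}2\Big)^{10}\sum_{m=1}^4(A_j^{m-1}g_j)(u)\,(f_jA_j^{4-m})(v)\le\frac{4\cdot2^3}{2^{10}}H_j(u,v).
\]
Therefore $D_j+B_j^4\le H_j/16\le H_{j+1}$, which completes the induction.

It remains to pass from level $j\ge i$ to level $j+1$. Suppose that $A_j(v,\cdot)\le cH_j(v,\cdot)$. The first edge of a walk from $v$ to $u$ has length at most $\ell(v,u)$, so \eqref{eq:ref} gives $A_j^m(v,u)\le2^{m-1}cH_j(v,u)$. Each block of \eqref{eq:next} is at most $A_j+A_j^2+A_j^3+A_j^4$. The corresponding rows of $A_{j+1}$ are thus at most $15cH_j\le256cH_{j+1}$. Columns are treated in the same way, using the last edge of the walk.
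\end{proof}

\section{Sampling from the Hierarchy}\label{sec:sampler}

\subsection{Shared Streams}

Let $\Omega\supseteq V_0\cup\dots\cup V_J$ be a set whose size is a power of two and is $M^{O(1)}$. A \emph{stream} is an i.i.d.\ sequence $(\xi_k,U_k)_{k\ge1}$, uniform on $\Omega\times[0,1]$. For a distribution $\mu$ on $\Omega$, let $K$ be the least $k$ with $U_k<\mu(\xi_k)$, and put $\pick(\mu)=\xi_K$.

Then $\pick(\mu)$ has law $\mu$. It is independent of $K$, which is geometric with mean $|\Omega|$. Given both, the first $K-1$ points are i.i.d.\ and conditioned on $U_k\ge\mu(\xi_k)$. Picks from one stream for distributions with disjoint supports are independent, because they are the first points to land in disjoint regions.

\begin{algorithm}
\caption{Top-Down Sampler}\label{alg}
\begin{algorithmic}[1]
\STATE Input independent streams, one for the sink and one for each $(j,m)\in\{0,\dots,J-1\}\times\{1,2,3\}$, and an independent uniform variable $W_e$ for each edge $e$ of each level.
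\STATE Pick a sink $v\in V_J$ with probability $A_J(o,v)/\kappa$. The level-$J$ path is $(o,v)$.
\FOR{$j=J-1,\dots,0$ and each edge $e$ of the level-$(j+1)$ path}
\STATE Draw the number $k$ of edges in the group of $e$, by applying its quantile function to $W_e$.
\FOR{$m=1,\dots,k-1$}
\STATE Use stream $(j,m)$ to pick the $m$th interior node of the group, from its conditional law given $e$, $k$ and the earlier interior nodes.
\ENDFOR
\STATE Replace $e$ by this group.
\ENDFOR
\STATE Output the states along the level-$0$ path.
\end{algorithmic}
\end{algorithm}

In Algorithm~\ref{alg}, different edges of a path have their interior nodes in disjoint time intervals. Their groups are therefore independent, although they share streams. By Proposition~\ref{prop:levels}, the output follows \eqref{eq:chain} conditioned on an event of probability $\kappa$, and so is within $\eps/4$ of \eqref{eq:chain}. Our task is to compute this output in constant depth, with high probability.

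\subsection{Lineages}

Fix $t\in\{1,\dots,n\}$ and put $\delta=\eps/(8n)$. Let $e_j=(a_j,b_j)$ be the edge of the level-$j$ path with $\tau(a_j)<t\le\tau(b_j)$. Let $\gamma_j$ be the group that replaces $e_{j+1}$, so that $e_j$ is one of its edges. The output at time $t$ is the state of $b_0$.

The \emph{lineage} $Z$ lists, in the order drawn, the sink and then the size and interior nodes of each of $\gamma_{J-1},\dots,\gamma_0$. It has at most $3J+1$ nodes. Write $P$ for its law.

The \emph{shape} of a lineage records the size of each $\gamma_j$, the position of $e_j$ in $\gamma_j$, and the rounded lengths
\[
\lambda_j=2^{\lfloor\log_2\ell(e_j)\rfloor},\qquad 0\le j\le J.
\]
These lengths are nondecreasing in $j$. There are therefore at most $10^J2^{J+1}n=M^{O(1)}$ shapes.

The \emph{future} $y^+=(y_0,\dots,y_r)$ consists of the nodes of $Z$ with time at least $t$, in increasing order of time. Their levels $j_0\le\dots\le j_r=J$ are fixed by the shape, no level occurs more than three times, and $y_r$ is the sink. The node $b_j$ is the projection of the first $y_i$ with $j_i\ge j$. For $i<r$, the pair $(y_i,y_{i+1})$ is an edge of $\gamma_{j_i}$ to the right of $e_{j_i}$, and every such edge arises once. Put
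\[
w^+(y^+)=\prod_{i<r}A_{j_i}(y_i,y_{i+1}).
\]
The \emph{past} $y^-$ and its weight $w^-$ are the mirror images. They are formed from the nodes with time less than $t$, in decreasing order of time, followed by the source at level $J$. The probability of $\gamma_j$ given $e_{j+1}$ is its weight divided by $A_{j+1}(e_{j+1})$. The product over $j$ telescopes, and every possible lineage $z$ satisfies
\begin{equation}\label{eq:factor}
P(z)=\kappa^{-1}A_0(e_0)\,w^-(y^-)\,w^+(y^+)\le2\,w^-(y^-)\,w^+(y^+).
\end{equation}

\section{Stitching Pasts to Futures}\label{sec:stitch}

For a fixed shape, call a past and a future \emph{compatible} if together they form a lineage of that shape with positive probability. We show that a small fixed pool of pasts contains a compatible partner for almost every future. We then show that knowing such a partner makes the future easy to predict.

\subsection{A Fixed Pool of Partners}

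\begin{proposition}\label{prop:pool}
Each shape can be given a pool of $M^{O(1)}$ pasts and a pool of $M^{O(1)}$ futures so that, with probability at least $1-\delta$, both halves of $Z$ have a compatible partner in the pools of its shape.
\end{proposition}

The pools do not depend on the random input of Algorithm~\ref{alg}, so they can be built into a circuit.

\begin{proof}
Fix a shape. Let $\Gamma^\pm$ be the sum of $w^\pm$ over all sequences with the prescribed levels that end in a sink or in the source, respectively. By \eqref{eq:ref},
\begin{equation}\label{eq:sumout}
\sum_{y_i\in V_{j_i}}f_{j_i}(y_i)A_{j_i}(y_i,y_{i+1})\le2f_{j_i}(y_{i+1})\le2f_{j_{i+1}}(y_{i+1}).
\end{equation}
Multiply $w^+$ by $f_{j_0}(y_0)\ge1$ and sum out $y_0,y_1,\dots$ in turn. With Proposition~\ref{prop:levels}(b), this gives
\[
\Gamma^+\le2^{3J}\sum_{v\text{ sink}}f_J(v)=M^{O(1)}.
\]
In the same way $\Gamma^-\le2^{3J}g_J(o)=M^{O(1)}$.

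We may assume that the shape has positive probability. Put $\nu^\pm=w^\pm/\Gamma^\pm$, and let $\varphi(y)$ be the $\nu^-$-mass of the pasts compatible with a future $y$. By \eqref{eq:factor}, the probability that $Z$ has this shape and future $y$ is at most $2\Gamma^-\Gamma^+\nu^+(y)\varphi(y)$. Draw $N$ pasts independently from $\nu^-$. On average over this pool, the probability that $Z$ has this shape and a future with no partner is at most
\[
2\Gamma^-\Gamma^+\sum_y\nu^+(y)\varphi(y)(1-\varphi(y))^N\le\frac{2\Gamma^-\Gamma^+}{N}.
\]
Some pool achieves this bound. Choose the pool of futures symmetrically, and take $N=M^{O(1)}$ large enough for a union bound over all shapes.
\end{proof}

\subsection{Prediction from a Partner}

A \emph{block product} on a list of nodes is a probability distribution under which the list splits into fixed, mutually independent blocks of at most five nodes.

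\begin{proposition}\label{prop:block}
Fix a shape and a past $\tilde y$. There is a set of at most $2^J$ block products such that every future $y$ compatible with $\tilde y$ satisfies
\[
w^+(y)\le M^{O(1)}Q^+(y)
\]
for some $Q^+$ in the set. The same holds with past and future exchanged.
\end{proposition}

The proof cuts the future at edges that are not too strong. The partner then confines one node of each piece to a small set, and the two estimates cancel up to a telescoping factor.

\begin{proof}
Abbreviate $f(y_i)=f_{j_i}(y_i)$, $g(y_i)=g_{j_i}(y_i)$ and $A(y_i,y_{i+1})=A_{j_i}(y_i,y_{i+1})$.

\emph{Cutting.} For each $m\ge0$ with $4m+3<r$, apply Proposition~\ref{prop:side} to the node $y_{4m+3}$ and its label number $j_{4m+2}$. If that label is $0$ we bound the edge entering the node, and otherwise the edge leaving it. In either case some $c\in\{4m+2,4m+3\}$ satisfies
\[
A(y_c,y_{c+1})\le256^{j_c-j_{c-1}}H_{j_c}(y_c,y_{c+1}).
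\]
This edge lies inside $e_{j_c+1}$, so its length is less than $2\lambda_{j_c+1}$. By \eqref{eq:ref},
\begin{equation}\label{eq:cut}
A(y_c,y_{c+1})\le\theta_c\,g(y_c)f(y_{c+1}),\qquad\theta_c=256^{j_c-j_{c-1}}16^{-j_c}(2\lambda_{j_c+1})^{10}.
\end{equation}
Cut the list after each chosen $c$. There are at most $J$ cuts and at most $2^J$ possible sets of cuts. We construct one block product for each set that occurs.

Every resulting block has at most five nodes, and every block but the last has at least three. No level occurs more than three times, which has two consequences. Different cuts have different levels $j_c$. Also, the block ending at a cut $c$ contains the first future node of level $j=j_c$, which is $b_j$.

\emph{Confining $b_j$.} Consider the lineage formed by $\tilde y$ and $y$. Its edge at level $j=j_c$ is $(\tilde a_j,b_j)$, where $\tilde a_j$ is determined by $\tilde y$ and the shape. Its group at that level has an interior node, so this edge is strong. The edge also has length at least $\lambda_j$. Hence $b_j$ belongs to
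\[
Y_j=\Big\{b\in V_j:\ A_j(\tilde a_j,b)>\tfrac1{32}16^{-j}\lambda_j^{10}g_j(\tilde a_j)f_j(b)\Big\}.
\]
This set depends only on $\tilde y$ and the shape. By \eqref{eq:ref},
\begin{equation}\label{eq:small}
\sum_{b\in Y_j}f_j(b)g_j(b)\le32\cdot16^j\lambda_j^{-10}\,\frac{(A_jg_j)(\tilde a_j)}{g_j(\tilde a_j)}\le64\cdot16^j\lambda_j^{-10}.
\end{equation}

\emph{Normalising.} For a block $y_a,\dots,y_c$ ending at a cut, and for the last block $y_{a'},\dots,y_r$, define
\[
F_c=f(y_a)\prod_{i=a}^{c-1}A(y_i,y_{i+1})\;g(y_c)\,\mathbb I(b_{j_c}\in Y_{j_c}),\qquad
F_*=f(y_{a'})\prod_{i=a'}^{r-1}A(y_i,y_{i+1}).
\]
By \eqref{eq:cut} and $f(y_0)\ge1$, every compatible future with these cuts satisfies
\[
w^+(y)\le F_*\prod_c\theta_cF_c .
\]
Let $\|F\|$ denote the sum of $F$ over all values of its block, with $y_r$ restricted to sinks. To bound $\|F_c\|$, put $j=j_c$ and sum out the nodes before $b_j$ using \eqref{eq:sumout}. The nodes after $b_j$ in the block all have level $j$, and we sum them out from the right using $A_jg_j\le2g_j$. This costs at most four factors of $2$ and leaves the sum in \eqref{eq:small}. Thus
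\[
\theta_c\|F_c\|\le2^{20}\,256^{j_c-j_{c-1}}\big(\lambda_{j_c+1}/\lambda_{j_c}\big)^{10}.
\]
The exponents $j_c-j_{c-1}$ sum to at most $J$. The levels $j_c$ are distinct and $\lambda_j$ is nondecreasing, so the ratios $\lambda_{j_c+1}/\lambda_{j_c}$ multiply to at most $n$. Therefore
\[
\prod_c\theta_c\|F_c\|\le2^{28J}n^{10}.
\]
Also $\|F_*\|\le16\sum_{v\text{ sink}}f_J(v)=M^{O(1)}$, by \eqref{eq:sumout} and Proposition~\ref{prop:levels}(b). We may now take $Q^+$ to be the product of the normalised functions $F/\|F\|$.

For the past, exchange $f$ with $g$ and rows with columns. The two cases of Proposition~\ref{prop:side} exchange roles, and the last block is bounded using $g_J(o)$.
\end{proof}

\subsection{Templates}

A \emph{template} is a shape together with a block product $Q$ on the nodes of a lineage of that shape. We set $Q(z)=0$ if $z$ has another shape. Apply Proposition~\ref{prop:block} to every member of the pools in Proposition~\ref{prop:pool}, and form all products $Q=Q^-Q^+$ within each shape. With \eqref{eq:factor}, this gives a fixed set $\mathcal T$ of $M^{O(1)}$ templates and a number $\Lambda=M^{O(1)}$ such that
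\begin{equation}\label{eq:cover}
\Pr\Big[P(Z)\le\Lambda\max_{Q\in\mathcal T}Q(Z)\Big]\ge1-\delta .
\end{equation}
Call a lineage \emph{covered} if it satisfies the inequality inside the brackets. Assign to each covered lineage a template that attains the maximum.

\section{Constant-Depth Implementation}\label{sec:circuit}

\subsection{Short Names for Lineages}

For a distribution $q$ on $\Omega$, an integer $h\ge0$ and a residue $\rho$ modulo $4^h$, let $\find(q,h,\rho)$ be the node $\xi_k$ of the first point in a stream with
\[
k\equiv\rho\pmod{4^h}\qquad\text{and}\qquad U_k<2^hq(\xi_k).
\]
Given a template $Q$, number its nodes $z_1,\dots,z_L$ in the order in which Algorithm~\ref{alg} draws them, so that $L\le3J+1$. Let $q_i$ be the conditional law of $z_i$ under $Q$ given the earlier nodes, chosen arbitrarily when undefined. It depends only on the earlier nodes in the same block.

A \emph{name of cost $h_1+\dots+h_L$} is a template $Q\in\mathcal T$ together with pairs $(h_i,\rho_i)$ for $i=1,\dots,L$. It is decoded by setting $z_i=\find(q_i,h_i,\rho_i)$, using the stream that Algorithm~\ref{alg} uses for that node.

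\begin{proposition}\label{prop:name}
With probability at least $1-2\delta$, some name of cost at most $h_*=O(\log M)$ decodes to $Z$, and each of its searches stops at the point selected by Algorithm~\ref{alg}.
\end{proposition}

There are at most $|\mathcal T|\,2^{3J+1+h_*}4^{h_*}=M^{O(1)}$ names of this cost, so a circuit can try all of them. Different blocks are decoded independently, so decoding takes only five rounds of searches.

\begin{proof}
Let $z$ be a covered lineage with assigned template $Q$. Let $\mu_i$ be the law from which Algorithm~\ref{alg} picks $z_i$, given the earlier entries of $z$. Put
\[
R_i=\max\{1,\mu_i(z_i)/q_i(z_i)\}.
\]
Since $Q(z)=\prod_iq_i(z_i)$,
\[
P(z)\prod_iR_i=\frac{P(z)}{Q(z)}\prod_i\max\{\mu_i(z_i),q_i(z_i)\}\le\Lambda\prod_i\big(\mu_i(z_i)+q_i(z_i)\big).
\]
For a fixed template the group sizes are fixed. Summing out $z_L,z_{L-1},\dots,z_1$ in turn shows that the last product has total mass at most $2^L$. Hence
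\begin{equation}\label{eq:moment}
\mathbb E\Big[\mathbb I(Z\text{ covered})\prod_iR_i\Big]\le\Lambda|\mathcal T|\,2^{3J+1}.
\end{equation}

Now condition on $Z=z$. Each node of the lineage is picked from a different stream, and later entries of the lineage depend on that stream only through the node picked. The streams therefore remain independent, and the $i$th is conditioned only on $\pick(\mu_i)=z_i$. Let $K_i$ be the index of its selected point.

Suppose that $2^h\ge R_i$ and $\rho\equiv K_i\pmod{4^h}$. The selected point then meets both conditions of $\find(q_i,h,\rho)$. There are at most $(K_i-1)/4^h$ earlier points with the same residue. Given $K_i$, each of them meets the second condition with probability at most
\[
\frac{2^h/|\Omega|}{1-1/|\Omega|}=\frac{2^h}{|\Omega|-1}.
\]
Since $\mathbb E[K_i-1]=|\Omega|-1$, the search stops too early with probability at most $2^{-h}$.

Let $h_i$ be the least $h$ with $2^h\ge R_i$ for which the search stops at $K_i$. For $h>\lceil\log_2R_i\rceil$, the event $h_i=h$ has probability at most $2^{1-h}$. It follows that
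\[
\mathbb E\big[2^{h_i/2}\,\big|\,Z=z\big]\le\sqrt{2R_i}+\sum_{h\ge1}2^{1-h/2}\le7R_i .
\]
The $h_i$ are conditionally independent, so \eqref{eq:moment} gives
\[
\mathbb E\Big[\mathbb I(Z\text{ covered})\,2^{\sum_ih_i/2}\Big]\le\Lambda|\mathcal T|\,14^{3J+1}=M^{O(1)}.
\]
Markov's inequality and \eqref{eq:cover} complete the proof.
\end{proof}

\subsection{The Circuit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Keep only the first $N'=\lceil|\Omega|\ln((3J+1)/\delta)\rceil$ points of each stream. For a fixed $t$, all the points selected by the lineage are kept, except with probability $\delta$. For every name of cost at most $h_*$, do the following in parallel. Reject the name if any search runs out of points or any required law is undefined.
\begin{enumerate}
\item Decode the name into a candidate lineage, in five rounds of searches.
\item Check every step of the candidate against Algorithm~\ref{alg}, with all checks made simultaneously. The sink and each interior node must equal the corresponding $\pick$. Each group size must equal the one given by $W_{e_{j+1}}$. Each $e_j$, read from the position recorded in the shape, must satisfy $\tau(a_j)<t\le\tau(b_j)$. The edges and laws in these checks are computed from the candidate, and each depends on a bounded number of its nodes.
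\end{enumerate}
By induction along the order of drawing, a candidate that passes every check is the true lineage. By Proposition~\ref{prop:name}, some candidate passes, except with probability $3\delta$. The output at time $t$ is the bitwise OR, over the passing candidates, of the state of $b_0$.

It remains to use finitely many random bits. Each $\xi_k$ is given by $\log_2|\Omega|$ fair bits. The real inputs $U_k$ and $W_e$ number $M^{O(1)}$, and they are only compared with thresholds from a fixed list of size $M^{O(1)}$. Read only the first $b=O(\log M)$ binary digits of each. For suitable $b$, no real input lies within $2^{-b}$ of a threshold, except with probability $\delta$. Outside this event, all comparisons are unchanged.

Every comparison is now a function of $O(\log M)$ bits, and so has a DNF of size $M^{O(1)}$. Selecting $W_e$ according to $e$, and selecting the first index at which a comparison succeeds, also take constant depth and size $M^{O(1)}$. The computation consists of a bounded number of layers of these operations.

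Run these circuits for all $t$ on the same random input. They jointly reproduce the output of Algorithm~\ref{alg}, except with probability $4n\delta=\eps/2$. That output is within $\eps/4$ of \eqref{eq:chain}.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Small-Space Sources}

\begin{corollary}\label{cor:space}
Every $n$-bit source of width $w$ can be sampled within $\eps$ in constant depth and size $(nw/\eps)^{O(1)}$.
\end{corollary}

\begin{proof}
The current vertex and the last printed bit form a chain with $2w$ states.
\end{proof}

Thus a distribution at distance $\Delta$ from all circuits of this depth and size is at distance at least $\Delta-\eps$ from all sources of width $w$.

A Markov chain remains Markov when its law is reweighted by a product of functions of single states. For polynomial $S$ and inverse-polynomial $\eps$, Theorem~\ref{thm:main} therefore gives $\AC$ samplers for
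\begin{itemize}
\item the prefix sums of $n$ fair bits, uniform Dyck paths, and random walks on any directed graph of polynomial size;
\item the posterior trajectory of a hidden Markov model, given any fixed observations;
\item the pair $(X,F(X))$ for uniform $X\in\{0,1\}^n$, and the uniform law on a nonempty $F^{-1}(1)$, whenever $F$ has an oblivious read-once branching program of polynomial width.
\end{itemize}

\subsection{Threshold Functions}

\begin{corollary}
Let $F(x)=\mathbb I(\sum_iw_ix_i\le\vartheta)$ on $\{0,1\}^n$, with arbitrary weights. The uniform law on $F^{-1}(1)$, if nonempty, and the pair $(X,F(X))$ for uniform $X$ can be sampled within $\eps$ in constant depth and size $(n/\eps)^{O(1)}$.
\end{corollary}

\begin{proof}
We use the rounding of \cite{GKMSVV}. We may take the weights and the threshold to be integers. Let $N_t(c)$ count the $x_{t+1:n}$ with $\sum_{i>t}w_ix_i\le c$, and put $\eta=\eps/(4n)$. For each $t$, classify the integers $c$ with $N_t(c)\ge1$ by $\lfloor\log_{1+\eta}N_t(c)\rfloor$. There are $O(n/\eta)$ classes, each with a least member.

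Start from $c_0=\vartheta$. Choose $x_t$ with probability $N_t(c_{t-1}-w_tx_t)/N_{t-1}(c_{t-1})$, and let $c_t$ be the least member of the class of $c_{t-1}-w_tx_t$. Every output of this chain lies in $F^{-1}(1)$. By telescoping, it has probability at most $(1+\eta)^n/N_0(\vartheta)$. The output is therefore within $(1+\eta)^n-1\le\eps/2$ of uniform, and Corollary~\ref{cor:space} applies. The function $1-F$ is also a threshold function, and mixing the two chains gives $(X,F(X))$.
\end{proof}

\subsection{One-Dimensional Quantum Systems}

\begin{corollary}
The outcome of measuring, in the computational basis, an $n$-qubit open-boundary matrix product state of bond dimension $\chi$ can be sampled within $\eps$ in constant depth and size $(n/\eps)^{O(\chi)}$.
\end{corollary}

\begin{proof}
By the canonical form \cite{PVWC}, the outcome $x_{1:n}$ has probability $\|T_{n,x_n}\cdots T_{1,x_1}\psi\|^2$. Here $\psi$ is a unit vector, $\sum_xT_{t,x}^*T_{t,x}=I$, and all spaces have dimension at most $\chi$. The normalised vector and the last outcome form a Markov chain.

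After each step, round the vector to an $\eta$-net of the unit sphere with at most $(3/\eta)^{2\chi}$ points. One rounding changes the law of the remaining outcomes of the exact process by at most $\eta$ in total variation. Introducing the roundings one at a time therefore costs at most $n\eta$. Take $\eta=\eps/(2n)$ and apply Corollary~\ref{cor:space}.
\end{proof}

A depth-$d$ circuit of nearest-neighbour gates on a line, applied to a fixed product state, gives bond dimension at most $4^d$. For constant $d$, its output can thus be sampled in $\AC$ to any inverse-polynomial error. K\"onig and Tomamichel \cite{KT} obtained an $\AC$ simulation of such circuits under depolarising noise, allowing classical inputs. Our statement has no inputs and needs no noise.

\section{Discussion}\label{sec:disc}

We have shown that constant depth and polynomial size suffice to sample any Markov chain, with no assumption on its kernels. The result concerns asymptotic complexity. The exponent $C$ given by the proof is large, and we have not tried to reduce it.

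The kernels are built into the circuit, and this is unavoidable. A sampler that received deterministic two-state kernels as input would compute parity with high probability, contradicting \cite{Hastad}.

Two questions remain. First, our size bound is polynomial in $1/\eps$, whereas exponentially small error is possible for symmetric functions \cite{Viola12}. We do not know whether it is possible for all chains with polynomially many states. Second, the proof relies on a lineage having just one past and one future. It does not cover Markov fields on trees with polynomially many states per vertex, where the same question can be asked.

\end{document}
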